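\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,vmargin={2.5cm,2.5cm},hmargin={2cm,2cm}]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\av}[1]{\langle #1 \rangle}

\begin{document}

\title{\bf Ground states of quantum spins with many neighbours:\\ the $1/z$ expansion to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the ground state energy of the quantum Heisenberg antiferromagnet on $\ZZ^d$ has, for every fixed spin, an asymptotic expansion to all orders in the inverse of the coordination number $z=2d$. The proof covers the XXZ model with $|\Delta|\le 1$ at every magnetisation, hence hard-core bosons at every density. It also applies to general regular graphs, with a remainder bounded by a return probability of the simple random walk. We compute the first two corrections to the classical energy, which confirm the prediction of spin-wave theory.
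\end{abstract}

\section{Introduction}

By a classical argument of Anderson \cite{A51}, the ground state energy per edge of the spin $S$ Heisenberg antiferromagnet on a bipartite $z$-regular graph is $-S^2e$, with $1\le e\le 1+1/(Sz)$. The Néel state, which gives the value $1$, is thus nearly optimal when each spin has many neighbours. On $\ZZ^d$, the spin-wave theory of Anderson \cite{A52} and Kubo \cite{K52}, carried one step further by Oguchi \cite{O60}, predicts that $e-1$ is asymptotic to $1/(2Sz)$ and that this is the first term of a series in powers of $1/z$. Series of this kind have become a standard tool for quantum lattice systems (see e.g.\ \cite{JV15,NQS14}), but their derivation is formal. Whether they describe the true energy at a fixed spin, such as $S=1/2$, has remained open.

The leading order is well understood. Brand\~ao and Harrow \cite{BH16} proved that product states are asymptotically optimal for general two-body interactions on graphs of large degree, and Farhat, Périce and Petrat \cite{FPP26} recently obtained the mean-field limit of the energy of the Bose--Hubbard model. For $S=1/2$ the antiferromagnet is also the Quantum Max-Cut problem, whose study has produced better trial states \cite{AGM20,MSS24} and refinements of Anderson's bound \cite{ALM25}. To our knowledge, the two sides do not meet even at order $1/z$. Expansions to all orders are known in the presence of a spectral gap, as in the work of Kirkwood and Thomas \cite{KT83} on strongly anisotropic spin systems, or that of Bo{\ss}mann, Petrat and Seiringer \cite{BPS21} on mean-field bosons. Here the volume goes to infinity before $z$ does, and the spin waves close the gap.

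\bigskip

We prove that the expansion in $1/z$ holds to all orders, uniformly in the volume. For the antiferromagnet on $\ZZ^d$ it begins with
\begin{equation}\label{intro}
e=1+\frac{1}{2Sz}+\Big(\frac{3}{8S}+\frac{1}{16S^2}\Big)\frac1{z^2}+O(z^{-3}).
\end{equation}
The result holds for the XXZ model with $|\Delta|\le1$, for every spin and every magnetisation (Theorems \ref{lattices} and \ref{coefficients}). It follows from an estimate valid on all vertex-transitive graphs and, at zero magnetisation, on all regular graphs: the energy is a polynomial in finitely many subgraph counts, up to an error controlled by a single return probability (Theorem \ref{general}). For instance, the optimum of Quantum Max-Cut on bipartite $z$-regular graphs whose girth exceeds an absolute constant is $\frac12+\frac1{4z}+\frac{3}{16z^2}+O(z^{-3})$ per edge. We do not address the convergence of these series, nor the order parameter.

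\bigskip

As Lieb did for the Bose gas \cite{L63}, we regard the ground state itself, rather than its square, as a probability measure. Its cumulants satisfy an exact recursion, akin to the equations of \cite{KT83}. They also satisfy a priori bounds, because the generating polynomial of the ground state has no zeros in a fixed polydisc. This last fact is a form of the quantum Lee--Yang theorem of Asano \cite{A70} and Suzuki and Fisher \cite{SF71}, whose consequences for ground states were recently studied by Wong, Bravyi, Gosset and Liu \cite{WBGL26} and by Wei \cite{W26}. We derive it as Borcea, Br\"and\'en and Liggett did for the exclusion process \cite{BBL09}.

The new point is that these bounds can replace the spectral gap, although they contain no small parameter. We iterate the recursion a bounded number of times, and sort the resulting diagrams by their number of independent cycles. Each cycle yields a factor $z^{-1/2}$, through an inequality of Littlewood. A large diagram with few cycles contains a long chain. Either this chain lies on a cycle, and the diagram is small because a random walk rarely returns, or the diagram factorises.

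\section{Ground state of the XXZ model}\label{sec:gs}

Let $G=(V,E)$ be a finite connected simple graph, regular of degree $z\ge1$, and let $P$ be its adjacency matrix divided by $z$. For a matrix $M$ indexed by $V$, we write $\av M=\mathrm{Tr}(M)/|V|$. Each vertex carries spin operators $S^1_x,S^2_x,S^3_x$ of spin $S\in\{\frac12,1,\frac32,\dots\}$, and the Hamiltonian is
\begin{equation}\label{H}
H=-\sum_{\{x,y\}\in E}\big(S_x^1S_y^1+S_x^2S_y^2+\Delta S_x^3S_y^3\big),\qquad -1\le\Delta\le1 .
\end{equation}
It commutes with $\sum_xS^3_x$. We call $m\in[-1,1]$ \emph{admissible} if $mS|V|$ is an eigenvalue of $\sum_xS_x^3$. We then write $-S^2|E|\,e(G)$ for the lowest eigenvalue of $H$ in the corresponding eigenspace, so that $e(G)$ depends on $S$, $\Delta$ and $m$. We put
\[
g=1-\Delta,\qquad v=1-m^2,\qquad \lambda=\frac{gv}2\in[0,1],\qquad \eta=\frac{\lambda v}{2}.
\]
If $G$ is bipartite and $\Delta=-1$, rotating the spins of one class by $\pi$ about the third axis turns $H$ into the antiferromagnet $\sum\mathbf S_x\cdot\mathbf S_y$. By rotation invariance, its lowest eigenvalue is attained at $m=0$. For $S=1/2$ and $\Delta=0$, the model describes hard-core bosons of density $(1+m)/2$. Throughout the paper we assume that
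\begin{equation}\label{hyp}
G\text{ is vertex-transitive}\qquad\text{or}\qquad m=0 .
\end{equation}

For $S=1/2$, the Hamiltonian acts on functions of $\sigma\in\{-1,1\}^V$ as
\begin{equation}\label{Hhalf}
H=-\frac z8\sum_{x,y}P_{xy}\big(2\tau_{xy}-1-g\sigma_x\sigma_y\big),
\end{equation}
where $\tau_{xy}$ exchanges $\sigma_x$ and $\sigma_y$. By the Perron--Frobenius theorem, its restriction to $\{\sum_x\sigma_x=m|V|\}$ has a unique ground state $\psi$, which is positive on this set. We normalise it by $\sum_\sigma\psi(\sigma)=1$.

Higher spins reduce to this case. Let $G_S$ be the graph on $V\times\{1,\dots,2S\}$ in which $(x,i)$ and $(y,j)$ are adjacent whenever $x$ and $y$ are. It is connected and regular, and it is vertex-transitive if $G$ is. Its spin $1/2$ Hamiltonian is \eqref{H}, with $\mathbf S_x$ replaced by the sum of the $2S$ spins above $x$. By uniqueness the ground state is symmetric in these $2S$ spins, so that they add up to spin $S$. Hence
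\begin{equation}\label{blowup}
e(G)\text{ for spin }S\quad\text{equals}\quad e(G_S)\text{ for spin }1/2 .
\end{equation}

In the rest of this section $S=1/2$. For $w\in\mathbb C^V$ near $0$, define
\[
\Psi(w)=\sum_\sigma\psi(\sigma)\prod_{x\in V}\big(1+w_x(\sigma_x-m)\big),\qquad \Phi=\log\Psi ,
\]
and, with $\partial_x=\partial/\partial w_x$,
\[
\varphi_x=\partial_x\Phi,\qquad\varphi_{xy}=\partial_x\partial_y\Phi,\qquad \kappa_n(x_1,\dots,x_n)=\partial_{x_1}\cdots\partial_{x_n}\Phi(0).
\]
The $\kappa_n$ are real symmetric tensors, invariant under the automorphisms of $G$. When $m=0$, the symmetry $\sigma\mapsto-\sigma$ shows that $\kappa_n=0$ for odd $n$. Thus $\kappa_1=0$ under \eqref{hyp}. We denote the matrix $\kappa_2$ by $T$. Its diagonal is zero, and its other entries are the covariances of the spins under $\psi$.

\begin{proposition}\label{apriori}
For $n\ge2$, $x\in V$ and $a_2,\dots,a_n\in[-1,1]^V$, one has
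\begin{equation}\label{tame}
\Big|\sum_{y_2,\dots,y_n}\kappa_n(x,y_2,\dots,y_n)\,a_2(y_2)\cdots a_n(y_n)\Big|\le(4n)^n .
\end{equation}
Moreover, the entries of $T$ are non-positive and its rows sum to $-v$. In particular $T$ has norm at most $v$ on $\ell^1$ and on $\ell^2$.
\end{proposition}

\begin{proof}
A polynomial is \emph{stable} if it does not vanish when all its variables have positive imaginary part. We use the following criterion of Borcea and Br\"and\'en \cite[Theorem 1.1]{BB09}. Let $\mathcal U$ be a linear map on the polynomials in $(\zeta_x)_{x\in V}$ of degree at most one in each variable. If $\mathcal U\big[\prod_x(\zeta_x+u_x)\big]$ is stable as a polynomial in $(\zeta,u)$, then $\mathcal U$ maps each stable polynomial to a stable polynomial or to zero.

Identify $\sigma$ with the monomial $\prod_{x:\sigma_x=1}\zeta_x$, and let $f$ be the polynomial corresponding to $\psi$. We first show that $f$ is stable. Let $H_{xy}$ be the term of an edge in \eqref{H} and let $\varepsilon>0$. Up to a positive factor, $\exp(-2\varepsilon H_{xy})$ fixes $1$ and $\zeta_x\zeta_y$, and sends $\zeta_x$ to $a\zeta_x+b\zeta_y$ and $\zeta_y$ to $a\zeta_y+b\zeta_x$, where
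\[
a=\exp(-\varepsilon\Delta)\cosh\varepsilon,\qquad b=\exp(-\varepsilon\Delta)\sinh\varepsilon .
\]
The criterion applies to this map provided that the quadratic form
\[
q=\zeta_x\zeta_y+u_xu_y+a(\zeta_xu_y+\zeta_yu_x)+b(\zeta_xu_x+\zeta_yu_y)
\]
is stable. The eigenvalues of $2q$ are $1+a+b$, $1-a-b$, $a-b-1$ and $b-a-1$. Since $|\Delta|\le1$, we have $a+b\ge1$ and $0<a-b\le1$, so only the first one is positive. Suppose that $q(\xi+i\xi')=0$ with $\xi\in\RR^4$ and $\xi'\in(0,\infty)^4$. Then $\xi$ and $\xi'$ are orthogonal for $q$ and $q(\xi)=q(\xi')>0$. This makes $q$ positive definite on a plane, which is impossible. Hence $q$ is stable.

The elementary symmetric polynomial of degree $(1+m)|V|/2$ is stable, by the Gauss--Lucas theorem applied to $t\mapsto\prod_x(t+\zeta_x)$. By Hurwitz's theorem, a non-zero limit of stable polynomials is stable. Trotter's formula then shows that the image of this elementary symmetric polynomial under $\exp(-tH)$ is stable. After normalisation this image tends to $f$ as $t\to\infty$, so $f$ is stable. Being homogeneous, $f$ also has no zero with $\mathrm{Re}\,\zeta_x>0$ for all $x$.

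Now
\[
\Psi(w)=f(\zeta)\prod_x\big(1-(1+m)w_x\big),\qquad\text{where}\quad\zeta_x=\frac{1+(1-m)w_x}{1-(1+m)w_x}.
\]
If $|w_x|<1/2$, the inequality $\arcsin s\le\pi s/2$ gives $|\arg\zeta_x|\le\pi|w_x|<\pi/2$. So $\Psi$ has no zero in the polydisc $\|w\|_\infty<1/2$. Since $\Psi$ is affine in $w_x$, the function $\varphi_x$ is there either zero or of the form $1/(w_x-w^*)$ with $|w^*|\ge1/2$. Therefore $|\varphi_x|\le4$ when $\|w\|_\infty\le1/4$. Cauchy's formula for $\varphi_x(s_2a_2+\dots+s_na_n)$ on the circles $|s_i|=1/(4n)$ gives \eqref{tame}.

Finally, fix $x\neq y$ and set the other variables of $f$ equal to $1$. By Hurwitz's theorem we get a stable polynomial $\pi_{--}+\pi_{+-}\zeta_x+\pi_{-+}\zeta_y+\pi_{++}\zeta_x\zeta_y$, where $\pi$ is the law of $(\sigma_x,\sigma_y)$. It vanishes at $\zeta_y=-(\pi_{--}+\pi_{+-}\zeta_x)/(\pi_{-+}+\pi_{++}\zeta_x)$. This M\"obius map would preserve the upper half-plane if $T_{xy}=4(\pi_{--}\pi_{++}-\pi_{+-}\pi_{-+})$ were positive. Hence $T_{xy}\le0$. The row sums are $-v$ because $\sum_y\sigma_y$ is constant and $\sigma_x$ has variance $v$.
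\end{proof}

We now write the eigenvalue equation in terms of $\Phi$. Put $\beta(w)=1-2mw-vw^2$ and
\begin{align*}
A(w,w')&=-\eta\,ww',\qquad\qquad B(w,w')=w'\big(1-\lambda\beta(w)\big),\\
C(w,w')&=-\tfrac12(w-w')^2-\tfrac g4\,\beta(w)\beta(w').
\end{align*}

\begin{proposition}\label{equations}
One has
\begin{equation}\label{energy}
e(G)=1-gm^2-g\av{PT}.
\end{equation}
Up to an additive constant,
\begin{equation}\label{rec}
\sum_xw_x\varphi_x=\sum_{x,y}P_{xy}\Big(A(w_x,w_y)+B(w_x,w_y)\varphi_x+C(w_x,w_y)(\varphi_x\varphi_y+\varphi_{xy})\Big).
\end{equation}
Moreover, for $n\ge2$,
\begin{equation}\label{sumrule}
\sum_x\kappa_{n+1}(x,y_1,\dots,y_n)=2mn\,\kappa_n(y_1,\dots,y_n)+2v\sum_{i<j}\mathbf 1_{y_i=y_j}\,\kappa_{n-1}\big((y_k)_{k\ne j}\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $s_x=\sigma_x-m$. On the support of $\psi$ we have $\sum_xs_x=0$, so \eqref{Hhalf} gives
\[
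\sum_{x,y}P_{xy}\big(2(\tau_{xy}-1)-gs_xs_y\big)\psi=|V|\,\big(e(G)-1+gm^2\big)\psi .
\]
Multiply by $\prod_x(1+w_xs_x)$ and sum over $\sigma$. Since $s_x^2=v-2ms_x$, multiplication by $s_x$ becomes the operator $vw_x+\beta(w_x)\partial_x$ acting on $\Psi$. The operator $\tau_{xy}$ becomes the exchange of $w_x$ and $w_y$. By testing on $1$, $w_x$, $w_y$ and $w_xw_y$, we see that $\tau_{xy}-1$ acts on $\Psi$ as
\[
-(w_x-w_y)(\partial_x-\partial_y)-(w_x-w_y)^2\partial_x\partial_y .
\]
We divide the resulting equation by $4\Psi$. Since $P$ is symmetric and stochastic with zero diagonal, we find that the right side of \eqref{rec} minus its left side equals $|V|(e(G)-1+gm^2)/4$. This proves \eqref{rec}, and taking $w=0$ gives \eqref{energy}.

In the same way, $\sum_xs_x=0$ becomes $\sum_x\varphi_x=\sum_x(-vw_x+2mw_x\varphi_x+vw_x^2\varphi_x)$. Differentiating $n$ times at $0$ gives \eqref{sumrule}.
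\end{proof}

\section{Ground state energy on graphs of large degree}

\subsection{Asymptotic expansion of the energy}

The \emph{excess} $\ell(F)$ of a finite connected multigraph $F$ is its number of independent cycles, namely $|E(F)|-|V(F)|+1$. We define
\[
t_F(G)=\frac1{|V|}\sum_{x\in V^{V(F)}}\ \prod_{ij\in E(F)}P_{x_ix_j},\qquad\qquad r_n(G)=\max_{x\in V}\,(P^n)_{xx}.
\]
The first quantity is a normalised number of homomorphisms from $F$ to $G$. Bounding the edges outside a spanning tree by $1/z$ shows that $t_F(G)\le z^{-\ell(F)}$. The second one is the largest return probability at time $n$.

\begin{theorem}\label{general}
For every integer $K\ge1$ there are a constant $c_K$ and a polynomial $Q_K$ with rational coefficients in $\Delta$, $m$, $1/S$ and finitely many of the $t_F(G)$, such that
\[
|e(G)-Q_K|\le c_K\,r_{4K}(G)^{1/4}
\]
for every vertex-transitive graph $G$, every $S$, every $\Delta\in[-1,1]$ and every admissible $m$. When $m=0$ the same statement holds, possibly with another polynomial, for every regular graph $G$.
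\end{theorem}

\begin{proof}
We have $t_F(G_S)=(2S)^{-\ell(F)}t_F(G)$ and $r_{4K}(G_S)=r_{4K}(G)/(2S)$. By \eqref{blowup} we may therefore take $S=1/2$. Put $\theta=r_{4K}(G)^{1/(4K)}\le1$. In view of \eqref{energy}, we have to approximate $\av{PT}$ up to $O(\theta^K)$. In this proof, no implicit constant depends on $G$, $\Delta$ or $m$.

If $\|u\|_1\le1$, then $\|P^{2K}u\|_2\le\theta^{2K}$ by the triangle inequality. H\"older's inequality for the spectral measure of $P$ at $u$ then gives
\begin{equation}\label{holder}
\|Pu\|_2\le\theta\,\|u\|_2^{1-1/(2K)}\qquad\text{when }\|u\|_1\le1 .
\end{equation}
Taking for $u$ the indicator of a vertex, we get $z^{-1/2}\le\theta$.

The sums that we shall meet are described by the following diagrams. We write $\delta_n$ for the tensor equal to $1$ when its $n$ indices coincide and to $0$ otherwise.

\begin{definition}
A network is a finite connected multigraph $D$ whose nodes are of three types:
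\begin{itemize}
\item $P$-nodes, which have degree $2$ and carry the matrix $P$;
\item $\delta$-nodes, which have some degree $n\ge3$ and carry $\delta_n$;
\item $\kappa$-nodes, which have some degree $n\ge2$ and carry $\kappa_n$.
\end{itemize}
We require that every cycle passes through a $P$-node. The value $W(D)$ is obtained by giving each edge an index in $V$, multiplying the tensors of the nodes, summing over all indices and dividing by $|V|$. A chain is a maximal connected set of nodes of degree $2$.
\end{definition}

For example, $\av{PT}$ is the value of a cycle with two nodes. A network $D$ without $\kappa$-nodes has value $t_F(G)$, with $\ell(F)=\ell(D)$: the edges of $F$ are the $P$-nodes, and its vertices are the classes of indices identified by the $\delta$-nodes. Every network has excess at least $1$, since it has no leaf.

\bigskip

\noindent\emph{Step 1: expanding a node.}
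Differentiate \eqref{rec} at $0$ with respect to $w_{x_1},\dots,w_{x_n}$, where $n\ge2$. The left side gives $n\kappa_n(x_1,\dots,x_n)$. By Leibniz's rule, the right side is a linear combination of pieces with $n$ open legs. Each piece has one $P$-node, joined to two $\delta$-nodes that stand for the sums over $x$ and $y$. A monomial $w_x^iw_y^j$ of $A$, $B$ or $C$ attaches $i$ legs to the first $\delta$-node and $j$ legs to the second. The other legs go to $\kappa$-nodes. There are four kinds of pieces:
\begin{itemize}
\item $A$ gives no $\kappa$-node;
\item $B\varphi_x$ gives one $\kappa$-node, joined to the first $\delta$-node;
\item $C\varphi_x\varphi_y$ gives two $\kappa$-nodes, one joined to each $\delta$-node;
\item $C\varphi_{xy}$ gives one $\kappa$-node, joined to both $\delta$-nodes.
\end{itemize}
Pieces containing $\kappa_1$ vanish. Both $\delta$-nodes have degree at least $2$, because $w_xw_y$ divides $A$ and $w_y$ divides $B$. We erase those of degree $2$, which are identity matrices. Pieces of the first three kinds are trees. Those of the last kind have a single cycle, and it contains the $P$-node.

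To \emph{expand} a $\kappa$-node of a network $D$ is to substitute these pieces for it. The results are networks: once all $P$-nodes are deleted, the operation substitutes a forest for a node of a forest. Thus $W(D)$ is a finite combination of values of networks which have exactly one more $P$-node, and excess $\ell(D)$ or $\ell(D)+1$. The coefficients lie in $\QQ[\Delta,m]$ and do not depend on $G$.

\bigskip

\noindent\emph{Step 2: the cost of a cycle.}
For a real matrix $M$, let $\|M\|_*$ be the largest $\ell^2$ norm of its rows, so that $\|P\|_*=z^{-1/2}$. For every real matrix $\Lambda$ we have Littlewood's inequality \cite{L30}
\begin{equation}\label{littlewood}
\Big|\sum_{x,y}\Lambda_{xy}M_{xy}\Big|\le2\,\|M\|_*\sup_{a,b\in[-1,1]^V}\ \sum_{x,y}\Lambda_{xy}\,a(x)b(y).
\end{equation}
Indeed, by Khintchine's inequality, the $\ell^2$ norm of the row $x$ of $\Lambda$ is at most twice the mean of $|(\Lambda b)(x)|$ over uniform signs $b$. It remains to apply the Cauchy--Schwarz inequality in each row.

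The tensors $P$ and $\delta_n$ satisfy \eqref{tame}, as $\kappa_n$ does. Consider a tree made of such nodes, with some open legs, and feed all open legs but one with vectors of $[-1,1]^V$. Contracting the nodes one by one towards the remaining leg produces a vector whose $\ell^\infty$ norm is $O(1)$. If we also feed the last leg and divide by $|V|$, we get a number which is $O(1)$.

Now take a network $D$ and, for this argument only, insert an identity matrix on each edge. As long as there is a cycle, remove a $P$-node lying on it. After $\ell(D)$ removals we are left with a tree having $2\ell(D)$ open legs. Divided by $|V|$, it defines a multilinear form of norm $O(1)$ on $\ell^\infty$. We put the removed matrices back one at a time, using \eqref{littlewood} with the other arguments fixed, and obtain
\begin{equation}\label{excess}
W(D)=O\big(z^{-\ell(D)/2}\big)=O\big(\theta^{\ell(D)}\big).
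\end{equation}
If a chain lies on a cycle, and $M$ is the product of the matrices along it, we may begin by removing this chain instead of a $P$-node. This gives
\begin{equation}\label{cutchain}
W(D)=O(\|M\|_*).
\end{equation}

\bigskip

\noindent\emph{Step 3: long chains.}
For $n=2$, the expansion of Step 1 reads
\begin{equation}\label{riccati}
T=-\eta P+\frac{1-\lambda}2\,(PT+TP)-\frac g4\,TPT+R,
\end{equation}
where the symmetric matrix $R$ collects the pieces of the last kind. Removing the $P$-node of such a piece leaves a tree. The bound on trees and \eqref{littlewood} therefore give $(Ra)(x)=O(z^{-1/2})$ for all $x\in V$ and $a\in[-1,1]^V$. So $R$ has norm $O(z^{-1/2})$ on $\ell^\infty$, and by symmetry also on $\ell^2$.

Apply \eqref{riccati} to a vector $u$:
\[
Tu=\Big(-\eta+\frac{1-\lambda}2\,T\Big)Pu+\Big(\frac{1-\lambda}2-\frac g4\,T\Big)PTu+Ru .
\]
By Proposition \ref{apriori}, both brackets have norm at most $1/2$ on $\ell^2$. Hence
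\[
\|Tu\|_2\le\|Pu\|_2+O(\theta)\|u\|_2 .
\]
It follows that $T$ also satisfies \eqref{holder}, up to a constant factor. Both $P$ and $T$ are contractions of $\ell^1$ and of $\ell^2$. We can thus iterate this bound $2K$ times, starting from the indicator of a vertex. The exponent of $\theta$ that results is
\[
\sum_{i=0}^{2K-1}\Big(1-\frac1{2K}\Big)^i=2K\Big(1-\Big(1-\frac1{2K}\Big)^{2K}\Big)\ge K .
\]
So every product $M$ of at least $2K$ factors $P$ or $T$ has $\|M\|_*=O(\theta^K)$. By \eqref{cutchain},
\begin{equation}\label{long}
W(D)=O(\theta^K)\quad\text{if a chain with at least $2K$ nodes lies on a cycle of }D .
\end{equation}

\bigskip

\noindent\emph{Step 4: chains that lie on no cycle.}
Suppose first that $G$ is vertex-transitive, and that $D$ has a bridge. Cutting the bridge leaves two parts $D_1$ and $D_2$, each with one open leg. Each part contains a cycle, because all degrees are at least $2$. Each part defines a vector of $\RR^V$ that is invariant under automorphisms, hence equal to a constant $W_i$. Therefore
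\begin{equation}\label{factor}
W(D)=W_1W_2 .
\end{equation}
We compute $W_i$ by summing over the index of the open leg and dividing by $|V|$. If this leg ends at a node of degree $2$, the sum removes the node, at the cost of a factor $1$ or $-v$, and the leg moves on to the next node. It eventually reaches a node of degree at least $3$, where it disappears: $\delta_{n+1}$ becomes $\delta_n$, and by \eqref{sumrule} $\kappa_{n+1}$ becomes either $\kappa_n$ or a node $\delta_3$ joined to a node $\kappa_{n-1}$. So $W_i$ is a combination, with coefficients in $\QQ[\Delta,m]$, of values of networks of excess $\ell(D_i)$. Note that $\ell(D_1)+\ell(D_2)=\ell(D)$.

Suppose now that $m=0$ and that $G$ is any regular graph. We discard all pieces containing a $\kappa$-node of odd degree, since they vanish. The polynomial $\beta$ is even. So both $\delta$-nodes of a piece have even degree, except for the monomial $w_xw_y$ of $C$, for which both have degree $3$. In that case we mark the $P$-node between them. Later expansions affect neither a marked node nor its two neighbours, so a marked node always forms a chain by itself. In any network obtained from $\av{PT}$ by expansions, deleting the marked nodes makes all degrees even, and then each remaining edge lies on a cycle. In these networks, every chain with at least two nodes therefore lies on a cycle.

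\bigskip

\noindent\emph{Step 5: conclusion.}
We prove the following claim by induction on $j\in\{1,\dots,K\}$. In the vertex-transitive case it concerns all networks, and in the other case those obtained from $\av{PT}$ by expansions.
\begin{quote}
For each network $D$ there is a rational polynomial $Q$ in $\Delta$, $m$ and the $t_F$ such that $W(D)=Q+O(\theta^j)$. Moreover, each product $t_{F_1}\cdots t_{F_k}$ occurring in $Q$ satisfies $\ell(F_1)+\dots+\ell(F_k)\ge\ell(D)$.
\end{quote}
For $j=1$ we take $Q=0$, by \eqref{excess}. Assume the claim for some $j<K$. Starting from $D$, we expand $\kappa$-nodes until each network either has no $\kappa$-node or has at least $6K^2$ $P$-nodes. This takes finitely many steps and never lowers the excess. Networks of the first sort have values $t_F(G)$. Let $D'$ be of the second sort.

If $\ell(D')\ge K$, then $W(D')=O(\theta^K)$ by \eqref{excess}. Otherwise $D'$ has at most $3K$ chains. Indeed, either it is a single cycle, or suppressing its nodes of degree $2$ leaves a multigraph of minimum degree at least $3$, which has at most $3(\ell(D')-1)$ edges. Some chain then has at least $2K$ nodes. If it lies on a cycle, $W(D')=O(\theta^K)$ by \eqref{long}.

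If it does not, we are in the vertex-transitive case, and $W(D')=W_1W_2$ as in \eqref{factor}. By \eqref{excess} we have $W_i=O(\theta)$. By the induction hypothesis $W_i=Q^{(i)}+O(\theta^j)$ for some polynomials $Q^{(i)}$, which are then also $O(\theta)$. Hence $W(D')=Q^{(1)}Q^{(2)}+O(\theta^{j+1})$. This proves the claim for $j+1$. The theorem is the case $j=K$, applied to $\av{PT}$.
\end{proof}

\subsection{Applications to lattices, hypercubes and graphs of large girth}

We consider three families of $z$-regular graphs:
\begin{itemize}
\item[(a)] the tori $(\ZZ/L\ZZ)^d$, with $z=2d$;
\item[(b)] the hypercubes $\{0,1\}^z$;
\item[(c)] the $z$-regular graphs of girth at least $L$, for which we take $m=0$.
\end{itemize}

\begin{theorem}\label{lattices}
For each of these families there are polynomials $e_0,e_1,\ldots\in\QQ[\Delta,m,1/S]$ with the following property. For every $K\ge0$ there are constants $c_K$ and $L_K$ such that
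\[
\Big|e(G)-\sum_{k=0}^K\frac{e_k}{z^k}\Big|\le\frac{c_K}{z^{K+1}}
\]
for every $z$, every $S$, every $\Delta\in[-1,1]$ and every admissible $m$, provided that $L\ge L_K$ in cases (a) and (c).
\end{theorem}

Since $c_K$ does not depend on $L$, case (a) gives the same expansion for the energy per edge of the infinite lattice $\ZZ^d$.

\begin{proof}
On a torus with $L>2n$, the steps of a closed walk of length $2n$ can be matched in opposite pairs. On a hypercube they can be matched in pairs of equal direction. In both cases $r_{2n}(G)\le(2n-1)!!\,z^{-n}$. If the girth exceeds $2n$, exactly $n$ steps move away from the starting point and the others are forced, so that $r_{2n}(G)\le4^nz^{-n}$. Theorem \ref{general}, with $2K+2$ in place of $K$, thus has an error $O(z^{-K-1})$.

Let $F$ be one of the finitely many multigraphs that occur in it, and take $L>|V(F)|+2$. Then $z^{|E(F)|}t_F(G)$ counts the homomorphisms from $F$ to $\ZZ^d$, to the hypercube or to the $z$-regular tree that send a given vertex to the origin. In the first two cases we sort them by the set of coordinates that they use. This gives a fixed combination of the $\binom dj$, or of the $\binom zj$, with $j<|V(F)|$. In the last case we sort them into orbits under the automorphisms of the rooted tree. The size of an orbit is a product of falling factorials of $z$ and $z-1$, of total degree less than $|V(F)|$. In all cases $t_F(G)$ is a rational polynomial in $1/z$. We substitute it in $Q_{2K+2}$ and drop the powers of $1/z$ beyond the $K$-th.

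It remains to see that the $e_k$ do not depend on $K$. Fix $S$, $\Delta$ and a dyadic $m$. For each large $z$ the family contains graphs on which $m$ is admissible, with $L$ as large as we wish. In case (c), where $m=0$, one can take bipartite Cayley graphs of finite quotients of the free product of $z$ copies of $\ZZ/2\ZZ$, which is residually finite. The coefficients of an asymptotic expansion are unique, and a polynomial is determined by its values at these parameters.
\end{proof}

\section{First coefficients and magnetisation curve}

The proof of Theorem \ref{general} computes each $e_k$ in finitely many steps. We carry this out up to the second order. Put $\nu=3$ for tori and hypercubes, and $\nu=2$ for graphs of large girth, so that the number of closed walks of length $4$ from a vertex is $\nu z^2+O(z)$.

\begin{theorem}\label{coefficients}
With $g=1-\Delta$ and $\lambda=g(1-m^2)/2$, one has
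\begin{align*}
e_0&=1-gm^2,\qquad\qquad e_1=\frac{\lambda^2}{2S},\\
e_2&=\frac{\nu\lambda^2}{2S}\Big((1-\lambda)^2+\frac{\lambda^2}4\Big)+\frac{\lambda^2}{4S^2}\Big(2\lambda-\frac74\lambda^2-gm^2\Big(1-\frac\lambda3\Big)\Big).
\end{align*}
\end{theorem}

For the antiferromagnet, $m=0$ and $\lambda=1$, which gives \eqref{intro}. Quantum Max-Cut asks for the largest eigenvalue of the sum over the edges of the projections $\frac14-\mathbf S_x\cdot\mathbf S_y$, with $S=1/2$. On a bipartite graph this is $(1+e)/4$ per edge, and $\nu=2$ gives the value stated in the introduction.

\begin{proof}[Proof of Theorem \ref{coefficients}]
Fix $S$, $\Delta$ and $m$ as at the end of the previous proof. We may take $G$ bipartite and vertex-transitive, with $L$ large. We work with spin $1/2$ on $G_S$, to which $V$, $P$ and $T$ now refer. We call a quantity \emph{negligible} if it is $O(z^{-3})$, and write $\equiv$ for equality up to negligible terms. The numbers $p_n=\av{P^n}$ vanish for odd $n$, and
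\[
p_2=\frac1{2Sz},\qquad p_4\equiv\frac{\nu}{2Sz^2},\qquad p_n\equiv0\quad\text{for }n\ge5 .
\]
We use the proof of Theorem \ref{general} with $K=6$, so that $\theta^K$ is negligible. The claim of Step 5 and the bound $t_F\le z^{-\ell(F)}$ give
\begin{equation}\label{order}
W(D)=O\big(z^{-\min(\ell(D),3)}\big).
\end{equation}
A \emph{word} is a product $M$ of factors $P$ and $T$ containing at least one $P$, and $|M|$ is its number of factors. Expanding a factor $T$ in $\av M$ gives networks of excess $2$ and traces of words that are not shorter. After a bounded number of expansions, the traces that still contain $T$ are negligible by \eqref{long}. Hence
\begin{equation}\label{words}
\av M=O(z^{-2})\quad\text{if }|M|\ge3,\qquad\qquad\av{PT}=-\eta p_2+O(z^{-2}).
\end{equation}

Let $\Phi_n$ be the homogeneous part of degree $n$ of $\Phi$. We introduce the quadratic forms $q_x=\partial_x\Phi_3$ and $[M]_x=w_x(Mw)_x$. Up to terms of degree $3$ and more,
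\[
C(w,w')=-\frac g4+\frac{gm}2(w+w')+(1-gm^2)ww'-\frac{1-\lambda}2(w^2+w'^2).
\]
In degrees $3$ and $4$, equation \eqref{rec} reads
\begin{align}
3\Phi_3&=\sum_x\Big((Jw)_x\,q_x+\big(2\lambda m[P]_x+gm[PT]_x\big)(Tw)_x\Big)+\cdots,\label{three}\\
4\Phi_4&=\sum_x\Big((Jw)_x\,\partial_x\Phi_4+\big(2\lambda m[P]_x+gm[PT]_x\big)q_x+\big(\lambda v[P]_x-(1-\lambda)[PT]_x\big)[T]_x\Big)\notag\\
&\qquad+\sum_{x,y}P_{xy}\Big(-\frac g4\,q_xq_y+gm[T]_xq_y+(1-gm^2)[T]_x[T]_y\Big)+\cdots,\label{four}
\end{align}
where $J=(1-\lambda)P-\frac g2PT$. The dots stand for the terms coming from $C\varphi_{xy}$. We only use these equations inside networks of excess $2$, where such terms are negligible by \eqref{order}.

\bigskip

We first identify two classes of negligible networks of excess $2$. A \emph{theta} consists of two nodes of degree $3$ joined by three paths. A node $\delta_4$ is read here as two adjacent nodes $\delta_3$. The \emph{size} of a theta is its number of nodes of degree $2$, plus twice its number of nodes $\kappa_3$. We claim that
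\begin{equation}\label{thetas}
\text{every theta of size at least $5$ is negligible.}
\end{equation}
By \eqref{riccati} and \eqref{three}, an expansion produces, up to negligible terms, thetas whose size is not smaller. By \eqref{long} it is therefore enough to treat thetas without $\kappa$-nodes. Let $i\le j\le k$ be the numbers of $P$-nodes on the three paths, so that $j\ge1$ and $i+j+k\ge5$. If $i=0$, the value is $p_jp_k$. If $i\ge1$, the entries of $P^i$ are at most $p_2$, so the value is at most $p_2\,p_{j+k}$, with $j+k\ge4$. Both are negligible.

Next, for words $M$ and $N$, put
\[
\DD_M=\sum_{x,y}M_{xy}\partial_x\partial_y,\qquad\qquad Y(M,N)=\frac1{|V|}\,\DD_M\DD_N\Phi_4 .
\]
Apply $\DD_M\DD_N$ to \eqref{four}. The term containing $J$ gives quantities $Y(M',N')$ with $|M'|+|N'|>|M|+|N|$. Every other term is a product $ff'$ of two quadratic forms, and gives
\begin{equation}\label{split}
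(\DD_Mf)(\DD_Nf')+(\DD_Nf)(\DD_Mf')+\text{thetas}.
\end{equation}
These thetas have size $|M|+|N|+2$ for the product $[P]_x[T]_x$, and larger size for all other products. By transitivity, $\DD_M[M']_x$ is a sum of two normalised traces of words of length $|M|+|M'|$. By transitivity and \eqref{sumrule}, $\DD_Mq_x=4m\av{MT}$. So if $|M|+|N|\ge3$, all the terms \eqref{split} are negligible, by \eqref{order}, \eqref{words} and \eqref{thetas}. Repeating the argument until \eqref{long} applies, we get
\begin{equation}\label{eights}
Y(M,N)\equiv0\qquad\text{if }|M|+|N|\ge3 .
\end{equation}

\bigskip

We now turn to the matrix $R$ of \eqref{riccati}, which is half the Hessian at $0$ of $\sum P_{xy}C\varphi_{xy}$. For a symmetric matrix $M$,
\begin{equation}\label{MR}
\av{MR}=-\frac g8\,Y(M,P)+gm\,X(M)+\frac{1-gm^2}{|V|}\sum_{x,y}M_{xy}P_{xy}T_{xy}-(1-\lambda)\av M\av{PT},
\end{equation}
where
\[
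X(M)=\frac1{|V|}\sum_{x,y,y'}P_{xy}M_{xy'}\,\kappa_3(x,y,y').
\]
For a word $M$, which we symmetrise if necessary, the second and third terms of \eqref{MR} are thetas of sizes $|M|+3$ and $|M|+2$.

If $|M|\ge3$, all four terms are negligible. The trace of a word of length at least $4$ may therefore be expanded as if $R$ were zero, which gives
\[
\av{P^3T}\equiv-\eta p_4,\qquad\av{PTPT}\equiv\eta^2p_4,\qquad\av{P^2TPT}\equiv0 .
\]
If $M=P^2$, the first two terms of \eqref{MR} are negligible. In the third one, \eqref{thetas} allows us to replace $T$ by $-\eta P$, and it then vanishes because the graph has no triangle. Thus $\av{P^2R}\equiv(1-\lambda)\eta p_2^2$, and \eqref{riccati} gives
\[
\av{P^2T}\equiv-(1-\lambda)\,\eta\,(p_4-p_2^2).
\]
If $M=P$, the last term of \eqref{MR} is zero and the third one is $\equiv-(1-gm^2)\eta p_2^2$. Using \eqref{riccati} once more, we arrive at
\begin{equation}\label{PT}
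\av{PT}\equiv-\eta p_2-(1-\lambda)^2\eta\,(p_4-p_2^2)-\frac g4\eta^2p_4-(1-gm^2)\eta p_2^2+gm\,X(P)-\frac g8\,Y(P,P).
\end{equation}

The theta $X(P)$ has size $4$. The only term of \eqref{three} that does not increase its size is $2\lambda m\,w_x(Pw)_x(Tw)_x$, in which we may replace $T$ by $-\eta P$. Two of the six ways of attaching the three legs give $p_2^2$, and the other four contain a triangle. Hence
\[
X(P)\equiv-\frac43\,\lambda m\,\eta\,p_2^2 .
\]

For $Y(P,P)$ we use \eqref{four} and \eqref{split}. The term containing $J$ is negligible by \eqref{eights}. Up to $O(z^{-2})$, we have
\[
\DD_P[P]_x=2p_2,\qquad\DD_P[T]_x=-2\eta p_2,\qquad\DD_P[PT]_x=0,\qquad\DD_Pq_x=-4m\eta p_2 .
\]
The only thetas of size less than $5$ are the sixteen that come from $[P]_x[T]_x$. Eight of them contain the factor $P_{xx}=0$, and the other eight have value $p_2\av{PT}\equiv-\eta p_2^2$. Listing the contributions in the order of \eqref{four}, we find
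\[
4Y(P,P)\equiv\Big(-32\lambda m^2\eta-16\lambda v\eta-8gm^2\eta^2+16gm^2\eta^2+8(1-gm^2)\eta^2\Big)p_2^2 ,
\]
that is, $Y(P,P)\equiv-\lambda\eta\,(3v+8m^2)\,p_2^2$.

We substitute these two values in \eqref{PT}, and use $g\eta=\lambda^2$ and $gv=2\lambda$:
\[
-g\av{PT}\equiv\lambda^2p_2+\lambda^2\Big((1-\lambda)^2+\frac{\lambda^2}4\Big)p_4+\lambda^2\Big(2\lambda-\frac74\lambda^2-gm^2\Big(1-\frac\lambda3\Big)\Big)p_2^2 .
\]
The theorem now follows from \eqref{energy}.
\end{proof}

Because the expansion is uniform in $m$, it also determines the response to a magnetic field. For hard-core bosons, this is the density as a function of the chemical potential.

\begin{corollary}
Fix $S$, $\Delta\in[-1,1)$ and $h\in(-g,g)$. Let $m_d$ be any limit point, as $L\to\infty$, of the mean of $\frac1{S|V|}\sum_xS_x^3$ in a ground state of $H-hSz\sum_xS_x^3$ on $(\ZZ/L\ZZ)^d$. Then $m_d$ has an asymptotic expansion to all orders in $1/z$, which begins with
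\[
m_d=\frac hg\Big(1-\frac{g^2-h^2}{4gSz}\Big)+O(z^{-2}).
\]
\end{corollary}

\begin{proof}
A ground state is supported on the admissible values of $m$ that maximise $e(G)+2hm$. For large $z$, the polynomial $\sum_{k\le K}e_kz^{-k}+2hm$ has second derivative in $m$ at most $-g$ on $[-1,1]$. By the implicit function theorem, its maximiser is an analytic function of $1/z$ near $0$, equal to $h/g$ at $0$. The admissible values become dense as $L\to\infty$. By Theorem \ref{lattices}, $m_d$ is therefore within $O(z^{-(K+1)/2})$ of this maximiser, for every $K$. The first two terms follow from the values of $e_0$ and $e_1$.
\end{proof}

\section{Appendix: comparison with spin-wave theory and numerics}

For the antiferromagnet on $\ZZ^d$, the formal computation of Oguchi \cite{O60} gives $e\approx(1+\frac{c}{2S})^2$, where
\[
c=1-\int_{[-\pi,\pi]^d}\sqrt{1-\Big(\frac1d\sum_{i=1}^d\cos k_i\Big)^2}\ \frac{dk}{(2\pi)^d}=\frac1{2z}+\frac3{8z^2}+O(z^{-3}).
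\]
Expanding the square gives exactly \eqref{intro}. Oguchi's formula is thus correct up to $O(z^{-3})$, for every spin.

For $S=1/2$, the expansion reads $1+z^{-1}+z^{-2}+O(z^{-3})$, and these three terms are already close to the truth in low dimension. On the square lattice they give $1.3125$. The Monte Carlo value is about $1.3389$ \cite{S26}, while Anderson's bounds only give the interval $[1,1.5]$.

\end{document}
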